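\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=25mm]{geometry}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{exm}{Example}[section]
\newtheorem{rem}[exm]{Remark}

\theoremstyle{plain}
\newtheorem{lem}[exm]{Lemma}
\newtheorem{prop}[exm]{Proposition}
\newtheorem{thm}[exm]{Theorem}
\newtheorem{cor}[exm]{Corollary}

\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZN}{\mathbb{Z}}
\newcommand{\RN}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}

\title{Collisions characterize weak disorder:\\
directed polymers on arbitrary graphs and Kahane's $1/2$-conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
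The second moment of the partition function of a directed polymer is an exponential moment of the collision measure of two independent paths. Its boundedness is the classical sufficient condition for weak disorder.
We prove a converse that holds for every law of paths on a countable set: a weak disorder phase exists if and only if the number of collisions has an exponential moment on some set of paths of positive probability.
Let $\alpha_c$ be the critical exponent of such moments.
For Gaussian disorder with any space--time profile, the critical inverse temperature satisfies $\alpha_c\le\beta_c^2\le2\alpha_c$, and both constants are optimal.
For general disorder, the same bounds hold asymptotically at high temperature.
The proof rests on a dimension-free inequality for Gaussian mixtures.
This inequality also proves the necessity half of a conjecture of Kahane: a measure that is regular for a Gaussian multiplicative chaos with covariance $K$ is a countable sum of measures of finite $e^{K/2}$-energy.
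As an application, we show that the polymer on a recurrent graph never has a weak disorder phase.
\end{abstract}

\section{Introduction}

A collision of two paths is a space--time point that lies on both of them.
In a directed polymer model, these are the points at which two replicas feel the same disorder, so the second moment of the partition function is an exponential moment of the number of collisions.
It is natural to ask how much of the phase diagram is determined by the collisions of just two paths.

Whether two independent random walks collide infinitely often has been studied since P\'olya~\cite{Polya}.
On a general graph, the answer is not decided by recurrence~\cite{KP}; criteria and examples can be found in~\cite{BPS,HP}.
Finer information is carried by the collision measure, which records where and when the collisions occur.
Its scaling limits were obtained by Nguyen~\cite{Nguyen} on $\ZN$, by Noda~\cite{Noda} in a general framework, and by Nakajima and Noda~\cite{NN} in the critical case of $\ZN^2$.
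In both \cite{Nguyen} and \cite{NN}, one motivation is the role of this measure in the moments of spatially inhomogeneous polymers.

The passage from collisions to polymers is well understood in one direction.
If the number of collisions has an exponential moment, then weak disorder holds at high temperature~\cite{IS,Bolthausen}, and a conditional exponential moment is already enough~\cite{Birkner}.
In the opposite direction, the results known to us use the geometry of the walk.
Weak disorder is absent on $\ZN$ and $\ZN^2$~\cite{CH,CSY}, and on graphs satisfying suitable heat kernel or volume estimates~\cite{CSZ,KKN}.
For arbitrary random walks on $\ZN^d$, Junk and Lacoin~\cite{JLgeneral} proved that a weak disorder phase exists exactly when an $L^2$ phase exists.
On general graphs, simple criteria fail~\cite{CSZ}.
For instance, two walks on a supercritical percolation cluster in $\ZN^3$ collide only finitely often, and yet there is no weak disorder phase~\cite{Nitzschner}.

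In this paper, we give a necessary and sufficient condition for a weak disorder phase in terms of the collision measure, with no assumption on the law of the path.
We also find the exact range in which the collisions of two paths locate the critical point.

We first describe the model.
Let $\cX$ be a countable set, and let $S=(S_n)_{n\ge1}$ be an $\cX$-valued process with law $P$; it need not be Markovian.
We identify a path $\gamma$ with the subset $\{(\gamma_n,n)\mid n\in\NN\}$ of $V\coloneqq\cX\times\NN$.
The \emph{collision measure} $\Pi_{\gamma,\gamma'}$ of two paths is the counting measure on $\gamma\cap\gamma'$.
Thus, for a function $h\colon V\to[0,\infty)$,
\[
    \Pi_{\gamma,\gamma'}(h)=\sum_{n=1}^\infty h(\gamma_n,n)\,\one_{\{\gamma_n=\gamma'_n\}}.
\]
We write $\Pi\coloneqq\Pi_{S^1,S^2}$, where $S^1$ and $S^2$ are independent copies of $S$.

Let $(\omega_v)_{v\in V}$ be i.i.d.\ random variables with mean $0$ and variance $1$, and assume that $\lambda(b)\coloneqq\log\EE[e^{b\omega_v}]$ is finite for all $b\in\RN$.
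Fix a function $h$ as above, which we call the \emph{profile}.
For $\beta\ge0$, the normalized partition function is
\begin{equation}\label{eq:W}
    W_n\coloneqq E\Biggl[\prod_{j=1}^n w_{(S_j,j)}\Biggr],
    \qquad
    w_v\coloneqq\exp\Bigl(\beta\sqrt{h(v)}\,\omega_v-\lambda\bigl(\beta\sqrt{h(v)}\bigr)\Bigr).
\end{equation}
The usual polymer corresponds to $h\equiv1$.
The martingale $W_n$ has an almost sure limit $W_\infty$.
We say that \emph{weak disorder} holds if $\EE[W_\infty]>0$, and that \emph{strong disorder} holds otherwise.
There is a critical value $\beta_c\in[0,\infty]$ such that weak disorder holds for $\beta<\beta_c$ and strong disorder holds for $\beta>\beta_c$; see Corollary~\ref{cor:mono}.

We compare $\beta_c$ with the \emph{collision exponent}
\begin{equation}\label{eq:alpha}
    \alpha_c\coloneqq\sup\Bigl\{a>0\;\Big|\;
    E^{\otimes2}\bigl[e^{a\Pi(h)};\,S^1,S^2\in A\bigr]<\infty
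    \text{ for some $A$ with $P(A)>0$}\Bigr\},
\end{equation}
where $\sup\emptyset\coloneqq0$.
This quantity does not involve the disorder.
For $h\equiv1$, the condition $\alpha_c>0$ says that some conditioned law $P(\,\cdot\mid A)$ has exponential intersection tails in the sense of Benjamini, Pemantle and Peres~\cite{BPP}.
Our first result is the following criterion.

\begin{thm}\label{thm:main}
    Assume that $h\le1$. Then
    \[
        \beta_c>0\quad\Longleftrightarrow\quad\alpha_c>0.
    \]
    Moreover, for each $\eta\in(0,1)$, there exists $\beta_0>0$, depending only on $\eta$ and the law of the disorder, such that the following holds for $\beta\in(0,\beta_0]$.
    If $\beta^2<(1-\eta)\alpha_c$, then weak disorder holds, and if $\beta^2>(2+\eta)\alpha_c$, then strong disorder holds.
\end{thm}

In particular, the existence of a weak disorder phase never depends on the law of the disorder.
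For Gaussian disorder, the comparison holds at all temperatures and for all profiles.

\begin{thm}\label{thm:gauss}
    Assume that the disorder is Gaussian. Then
    \begin{equation}\label{eq:sandwich}
        \alpha_c\le\beta_c^2\le2\alpha_c,
    \end{equation}
    and neither constant can be improved.
    More precisely, suppose that weak disorder holds at $\beta>0$.
    For any $\varepsilon,R>0$, there exist a set $A$ of paths with $P(A)\ge\EE[W_\infty]-\varepsilon$ and a constant $C<\infty$ such that
    \begin{equation}\label{eq:tail}
        P\bigl(S\in A,\ \beta^2\,\Pi_{\gamma,S}(h)>u\bigr)\le Ce^{-u/2-R\sqrt u},
        \qquad\forall\gamma\in A,\ u\ge0.
    \end{equation}
    If $\sup_n\EE[W_n^p]<\infty$ for some $p\in(1,2]$, then $A$ and $C$ can be chosen so that \eqref{eq:tail} holds with $Ce^{-pu/2}$ on the right-hand side, and hence $p\beta^2\le2\alpha_c$.
\end{thm}

The first inequality in \eqref{eq:sandwich} is the usual second moment argument, and the second is the new one.
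Since both are attained, $\alpha_c$ does not determine $\beta_c$ exactly.
The set $A$ cannot be dispensed with either; see Appendix~\ref{sec:examples} for these three facts.

Theorem~\ref{thm:gauss} is a special case of a result on random translations of a Gaussian sequence.
Let $I$ be a countable set, let $I_n\uparrow I$ be finite subsets, and set $\langle x,x'\rangle_n\coloneqq\sum_{i\in I_n}x_ix'_i$ for $x,x'\in\RN^I$.

\begin{thm}\label{thm:shift}
    Let $G=(G_i)_{i\in I}$ be i.i.d.\ standard Gaussian variables, and let $X$ be an independent random element of $\RN^I$ with law $\mu$.
    Assume that the law of $G+X$ is absolutely continuous with respect to that of $G$.
    Then, for any $\varepsilon,R>0$, there exist $A\subseteq\RN^I$ with $\mu(A)\ge1-\varepsilon$ and $C<\infty$ such that
    \begin{equation}\label{eq:shift}
        \mu\bigl(\{x'\in A\mid\langle x,x'\rangle_n\ge u\}\bigr)\le Ce^{-u/2-R\sqrt u},
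        \qquad\forall x\in A,\ n\in\NN,\ u\ge0.
    \end{equation}
    If the density belongs to $L^p$ for some $p\in(1,2]$, then $A$ and $C$ can be chosen so that \eqref{eq:shift} holds with $Ce^{-pu/2}$ on the right-hand side.
\end{thm}

This theorem answers a question that goes back to the paper in which Kahane~\cite{Kahane} introduced Gaussian multiplicative chaos.
Let $\sigma$ be a Borel probability measure on a compact metric space $T$.
Let $(X_j)_{j\ge1}$ be independent centered Gaussian fields on $T$ with continuous non-negative covariances $k_j$, and set $K\coloneqq\sum_jk_j$.
The measure $\sigma$ is called \emph{regular} if the martingale
\[
    M_n\coloneqq\int_T\exp\Biggl(\sum_{j=1}^n\Bigl(X_j(t)-\frac12k_j(t,t)\Bigr)\Biggr)\sigma(dt)
\]
is uniformly integrable.
Kahane conjectured that $\sigma$ is regular if and only if it is a countable sum of measures of finite energy for the kernel $e^{K/2}$.
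Sato and Tamashiro~\cite{ST} disproved the equivalence; the condition is not sufficient, as Example~\ref{exm:product} also shows.
To our knowledge, its necessity has remained open, even with $1/2$ replaced by a smaller positive constant.
The closest result we know is due to Shamov~\cite{Shamov}, who obtained polynomial moments of $K$ after an equivalent change of measure.

\begin{cor}\label{cor:kahane}
    If $\sigma$ is regular, then it is a countable sum of measures $\sigma_l$ satisfying
    \[
        \iint e^{K(s,t)/2}\,\sigma_l(ds)\,\sigma_l(dt)<\infty.
    \]
\end{cor}

We return to polymers and record three consequences.
The first holds even on graphs such as the comb, where two walks collide only finitely often~\cite{KP}.
For the group $\ZN^d$, the second is due to Junk and Lacoin~\cite{JLgeneral}.

\begin{cor}\label{cor:appl}
    Let $h\equiv1$.
    \begin{enumerate}[label=\textup{(\roman*)}]
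        \item Let $S$ be an irreducible recurrent Markov chain started from a point, and assume that it has a reversible measure $\pi$ with $\inf_x\pi(x)>0$. Then $\beta_c=0$.
        This applies to the simple random walk on every recurrent, connected, locally finite graph.
        \item Let $S$ be a random walk on a countable group, started from the identity. Then $\beta_c>0$ if and only if $S^1$ and $S^2$ almost surely collide only finitely often.
        \item For the simple random walk on $\ZN^d$, $d\ge3$, with Gaussian disorder, $\alpha_c\le\beta_c^2\le\frac{2d}{d+2}\,\alpha_c$.
    \end{enumerate}
\end{cor}

The constant $1/2$ in \eqref{eq:tail} has the following explanation.
Call a path good if the partition function stays bounded when the environment is size-biased along that path.
Fix a good path $\gamma$, and let $B$ be the set of good paths $\gamma'$ with $\beta^2\Pi_{\gamma,\gamma'}(h)\ge u$.
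Write $P(B)=e^{-b}$, and let $W^B$ be the partition function of $P(\,\cdot\mid B)$.
Since the paths in $B$ are good, $W^B$ is at most of order $e^b$ under its own size-biased law.
Size-biasing along $\gamma$ multiplies $W^B$ by at least $e^u$, so $W^B$ is at most of order $e^{b-u}$ under the original law.
It remains to know that the typical value of $W^B$ under the original law is at least the reciprocal of its typical value under the size-biased law.
This gives $b-u\ge-b$, that is, $P(B)\le e^{-u/2}$.

The difficulty lies in the last step, because no moment of $W^B$ beyond the first is under control.
We obtain it from Ehrhard's inequality~\cite{Ehrhard}.
The idea of using that inequality for the lower tail of a convex function is due to Paouris and Valettas~\cite{PV}.
It was developed by Chen~\cite{Chen}, and Liu and Xie~\cite{LX} used it to compare moments of polymers and of multiplicative chaos.
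The new point here is to apply it to the set $B$, under the two size-biasings just described.

The remaining sections are arranged as follows.
Section~\ref{sec:prelim} recalls size-biasing, the second moment method and Gaussian convexity.
The inequality for Gaussian mixtures is proved in Section~\ref{sec:mixture}, and Section~\ref{sec:compare} compares different laws of the disorder.
We deduce the theorems in Section~\ref{sec:proof} and the corollaries in Section~\ref{sec:cor}.
Appendix~\ref{sec:examples} contains the examples showing optimality.

\medskip
\textbf{Notation and conventions.}
\begin{enumerate}[leftmargin=*,label=\textup{(\arabic*)}]
    \item The symbols $P$ and $E$ refer to the path, and $\PP$ and $\EE$ refer to the disorder or to a Gaussian vector.
    \item The expectation of $Y$ restricted to an event $B$ is written $\EE[Y;B]$. All sets are assumed measurable.
    \item The letter $N$ stands for a standard Gaussian variable, and $\Phi$ for its distribution function.
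    \item The minimum and maximum of $a$ and $b$ are denoted by $a\wedge b$ and $a\vee b$.
\end{enumerate}

\section{Preliminary results}\label{sec:prelim}

This section gathers three standard tools in the form in which we need them.

\subsection{The size-biased environment}

For a path $\gamma$, let $\PP_\gamma$ be the product measure on $\RN^V$ obtained from $\PP$ by tilting the law of $\omega_v$ by $w_v$ for each $v\in\gamma$.
Set $\QQ\coloneqq\int\PP_\gamma\,P(d\gamma)$.
Since $W_n$ may depend on infinitely many variables, we also fix finite sets $V_n\uparrow V$ and define
\begin{equation}\label{eq:Z}
    Z_n\coloneqq\int\prod_{v\in\gamma\cap V_n}w_v\,P(d\gamma).
\end{equation}

\begin{lem}\label{lem:regular}
    We have $Z_n\to W_\infty$, $\PP$-almost surely.
    Moreover, there is a set $A_0$ of paths such that $P(A_0)=\EE[W_\infty]$ and $\int_{A_0}\PP_\gamma\,P(d\gamma)$ is absolutely continuous with respect to $\PP$.
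\end{lem}

\begin{proof}
    The variables $W_n$ and $Z_n$ are the densities of $\QQ$ with respect to $\PP$ along two filtrations, each of which generates the whole $\sigma$-field.
    By \cite[Theorem~4.3.5]{Durrett}, both converge $\PP$-almost surely to the density of the absolutely continuous part of $\QQ$, and this part is $\QQ(\,\cdot\cap\Omega_0)$ with $\Omega_0\coloneqq\{\sup_nZ_n<\infty\}$.

    Changing finitely many $\omega_v$ multiplies $Z_n$ by a factor that is bounded above and below uniformly in $n$.
    Hence $\Omega_0$ is a tail event, and $\PP_\gamma(\Omega_0)\in\{0,1\}$ for every $\gamma$.
    Set $A_0\coloneqq\{\gamma\mid\PP_\gamma(\Omega_0)=1\}$.
    Then
    \[
        \int_{A_0}\PP_\gamma\,P(d\gamma)=\QQ(\,\cdot\cap\Omega_0)=W_\infty\,d\PP,
    \]
    which gives both claims about $A_0$.
\end{proof}

\subsection{The second moment method}

\begin{lem}\label{lem:second}
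    If the disorder is Gaussian and $\beta^2<\alpha_c$, then weak disorder holds.
\end{lem}

\begin{proof}
    Choose $A$ as in \eqref{eq:alpha} for some $a\ge\beta^2$, and let $W_n^A\le W_n$ be obtained by restricting the expectation in \eqref{eq:W} to $\{S\in A\}$.
    Since $\EE[w_v^2]=e^{\beta^2h(v)}$,
    \[
        \EE\bigl[(W_n^A)^2\bigr]\le E^{\otimes2}\bigl[e^{a\Pi(h)};\,S^1,S^2\in A\bigr]<\infty.
    \]
    The martingale $W_n^A$ thus converges in $L^2$, and $\EE[W_\infty]\ge P(A)>0$.
\end{proof}

\subsection{Gaussian convexity}

Let $G$ be a standard Gaussian vector in $\RN^m$.
Ehrhard's inequality~\cite{Ehrhard} states that, for non-empty closed convex sets $K_0,K_1\subseteq\RN^m$ and $s\in(0,1)$,
\[
    \Phi^{-1}\bigl(\PP(G\in(1-s)K_0+sK_1)\bigr)
    \ge(1-s)\,\Phi^{-1}\bigl(\PP(G\in K_0)\bigr)+s\,\Phi^{-1}\bigl(\PP(G\in K_1)\bigr).
\]
We use it through the following known consequences.

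\begin{lem}\label{lem:ehrhard}
    Let $F\colon\RN^m\to\RN$ be convex.
    \begin{enumerate}[label=\textup{(\roman*)}]
        \item The function $g(y)\coloneqq\inf\{t\mid\PP(F(G)\le t)\ge\Phi(y)\}$ is finite, non-decreasing and convex on $\RN$, and $g(N)$ has the same law as $F(G)$.
        \item If $\EE[e^{sF(G)}]<\infty$ for all $s>0$, then $\Psi(s)\coloneqq s^{-1}\log\EE[e^{sF(G)}]$ is convex on $(0,\infty)$.
    \end{enumerate}
\end{lem}

\begin{proof}
    The function $g$ is the quantile function of $F(G)$ composed with $\Phi$, so only its convexity needs a proof.
    For $y_0,y_1\in\RN$, the convex sets $K_i\coloneqq\{F\le g(y_i)\}$ have Gaussian measure at least $\Phi(y_i)$.
    On $(1-s)K_0+sK_1$, we have $F\le(1-s)g(y_0)+sg(y_1)$, and this set has measure at least $\Phi((1-s)y_0+sy_1)$ by Ehrhard's inequality.
    This proves (i). Part (ii) is \cite[Theorem~1]{Chen}.
\end{proof}

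\section{An overlap inequality for Gaussian mixtures}\label{sec:mixture}

The aim of this section is Proposition~\ref{prop:mixture} below, which is the core of the paper.
Let $\mu$ be a probability measure on $\RN^m$, let $G$ be a standard Gaussian vector in $\RN^m$, and set
\[
    f(y)\coloneqq\int e^{\langle x,y\rangle-|x|^2/2}\,\mu(dx).
\]
Thus $f$ is the density of the law of $G+X$ with respect to that of $G$, where $X$ has law $\mu$ and is independent of $G$.

\begin{prop}\label{prop:mixture}
    Let $M>0$.
    \begin{enumerate}[label=\textup{(\roman*)}]
        \item Let $z\ge1$ and $A\coloneqq\{x\mid\PP(f(x+G)\le M)\ge\Phi(z)\}$.
        Then, for all $x\in A$ and $u\ge z^2$,
        \[
            \mu\bigl(\{x'\in A\mid\langle x,x'\rangle\ge u\}\bigr)\le e^2M\exp\Bigl(-\frac u2-\frac{z\sqrt u}2\Bigr).
        \]
        \item Let $p\in(1,2]$ and $A\coloneqq\{x\mid\EE[f(x+G)^{p-1}]\le M^{p-1}\}$.
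        Then, for all $x\in A$ and $u\ge0$,
        \[
            \mu\bigl(\{x'\in A\mid\langle x,x'\rangle\ge u\}\bigr)\le Me^{-pu/2}.
        \]
    \end{enumerate}
\end{prop}

We prepare a lemma that relates the quantiles of a convex function under the Gaussian law and under the tilted law.

\begin{lem}\label{lem:quantile}
    Let $F\colon\RN^m\to\RN$ be convex with $\EE[e^{F(G)}]=1$.
    Let $z\ge1$, $u\ge z^2$ and $b\in\RN$ satisfy
    \begin{equation}\label{eq:two conditions}
        \PP\bigl(F(G)\le b-u\bigr)\ge\Phi(z),
        \qquad
        \EE\bigl[e^{F(G)};\,F(G)>b\bigr]\le\Phi(-1).
    \end{equation}
    Then $b\ge u/2+z\sqrt u/2-2$.
\end{lem}

\begin{proof}
    The assumption $u\ge z^2$ gives $u\ge u/2+z\sqrt u/2$.
    We may therefore assume that $b-u\le-2$.
    Let $g$ be as in Lemma~\ref{lem:ehrhard}(i).
    By the first condition in \eqref{eq:two conditions}, $g(z)\le b-u\le-2$.
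    Since $\EE[e^{g(N)}]=1$, the function $g$ is not constant.
    Being convex and non-decreasing, it is continuous and tends to infinity, so $g(y_1)=b$ for some $y_1>z$.

    Let $\ell$ be the affine function with $\ell(z)=b-u$ and $\ell(y_1)=b$.
    Its slope is $a\coloneqq u/(y_1-z)>0$.
    Since $g(z)\le\ell(z)$ and $g(y_1)=\ell(y_1)$, convexity yields
    \begin{equation}\label{eq:chord}
        g\le\ell\quad\text{on }[z,y_1],
        \qquad
        g\ge\ell>b\quad\text{on }(y_1,\infty).
    \end{equation}
    Set $J\coloneqq\EE[e^{\ell(N)}]=\exp(b-u-az+a^2/2)$.
    Under the tilt by $e^{\ell(N)}/J$, the variable $N$ is Gaussian with mean $a$ and variance $1$.
    From \eqref{eq:chord} and the second condition in \eqref{eq:two conditions}, we get
    \[
        J\,\Phi(a-y_1)=\EE\bigl[e^{\ell(N)};\,N>y_1\bigr]\le\EE\bigl[e^{g(N)};\,N>y_1\bigr]\le\Phi(-1)<0.16.
    \]
    Using also that $g\le-2$ on $(-\infty,z]$, we obtain
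    \[
        J\,\Phi(y_1-a)=\EE\bigl[e^{\ell(N)};\,N\le y_1\bigr]\ge\EE\bigl[e^{g(N)};\,z\le N\le y_1\bigr]\ge1-0.16-e^{-2}>0.7.
    \]
    These two displays show that $y_1>a$ and $J>0.7>e^{-1}$.
    The latter means that
    \begin{equation}\label{eq:b lower}
        b\ge u+az-\frac{a^2}2-1.
    \end{equation}
    The former gives $u=a(y_1-z)>a(a-z)$.
    Hence $0<a<a_0$, where $a_0$ is the positive root of $a_0^2=u+a_0z$; note that $a_0\ge\sqrt u$.
    The right-hand side of \eqref{eq:b lower} is concave in $a$, so its minimum over $[0,a_0]$ is attained at an endpoint.
    Therefore,
    \[
        b\ge\min\Bigl\{u,\ \frac u2+\frac{a_0z}2\Bigr\}-1\ge\frac u2+\frac{z\sqrt u}2-1.\qedhere
    \]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mixture}]
    The two parts begin in the same way.
    Fix $x\in A$, $u$ and $r>0$, and set
    \[
        B\coloneqq\{x'\in A\mid\langle x,x'\rangle\ge u,\ |x'|\le r\}.
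    \]
    It suffices to bound $\mu(B)$, since we can then let $r\to\infty$.
    Assume that $\mu(B)>0$, and define
    \[
        b\coloneqq\log\frac M{\mu(B)},
        \qquad
        F(y)\coloneqq\log\Bigl(\frac1{\mu(B)}\int_Be^{\langle x',y\rangle-|x'|^2/2}\,\mu(dx')\Bigr).
    \]
    The function $F$ is Lipschitz, and it is convex by H\"older's inequality.
    For every measurable $\varphi\ge0$, the Gaussian shift formula gives
    \begin{equation}\label{eq:CM}
        \EE\bigl[e^{F(G)}\varphi(G)\bigr]=\frac1{\mu(B)}\int_B\EE[\varphi(x'+G)]\,\mu(dx').
    \end{equation}
    In particular, $\EE[e^{F(G)}]=1$.
    We now restrict the integral defining $f$ to $B$, where $\langle x,x'\rangle\ge u$.
    This yields, for all $y\in\RN^m$,
    \begin{equation}\label{eq:pointwise}
        e^{F(y)-b}\le\frac{f(y)}M,
        \qquad
        e^{F(y)-(b-u)}\le\frac{f(x+y)}M.
    \end{equation}

    We prove (i).
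    Since $x\in A$, the second inequality in \eqref{eq:pointwise} gives $\PP(F(G)\le b-u)\ge\Phi(z)$.
    Since $B\subseteq A$, the first inequality in \eqref{eq:pointwise} and \eqref{eq:CM} give
    \[
        \EE\bigl[e^{F(G)};\,F(G)>b\bigr]\le\frac1{\mu(B)}\int_B\PP\bigl(f(x'+G)>M\bigr)\,\mu(dx')\le\Phi(-z)\le\Phi(-1).
    \]
    Lemma~\ref{lem:quantile} thus applies, and the claim follows from $\mu(B)=Me^{-b}$.

    We turn to (ii).
    In the same manner, \eqref{eq:CM} and \eqref{eq:pointwise} imply that
    \[
        \EE\bigl[e^{(p-1)F(G)}\bigr]\le e^{(p-1)(b-u)},
        \qquad
        \EE\bigl[e^{pF(G)}\bigr]\le e^{(p-1)b}.
    \]
    In the notation of Lemma~\ref{lem:ehrhard}(ii), we have $\Psi(p-1)\le b-u$, $\Psi(p)\le(p-1)b/p$ and $\Psi(1)=0$.
    The point $1$ is the convex combination of $p-1$ and $p$ with weights $p-1$ and $2-p$.
    Hence,
    \[
        0\le(p-1)\Psi(p-1)+(2-p)\Psi(p)\le(p-1)\Bigl(\frac{2b}p-u\Bigr).
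    \]
    Thus $b\ge pu/2$, as required.
\end{proof}

\begin{rem}
    The constants in Proposition~\ref{prop:mixture} do not depend on $m$ or $\mu$, which gives it a statistical meaning.
    Suppose that the laws of $G+X$ and $G$ are within total variation distance $\delta$.
    Then $\EE[f(G);f(G)>2]\le2\delta$.
    With $M=2$ and $z=1$ in (i), Markov's inequality gives $\mu(A^c)\le2\delta/\Phi(-1)\le13\delta$, while $\iint_{A\times A}e^{\langle x,x'\rangle/2}\,\mu(dx)\,\mu(dx')$ is bounded by a universal constant.
    The last integral is the second moment of the likelihood ratio for the signal $X/\sqrt2$ restricted to $\{X\in A\}$.
    In this sense, the second moment method with a truncated prior loses at most a factor $\sqrt2$ in the signal strength, in every Gaussian detection problem.
\end{rem}

\section{Comparison of disorder laws}\label{sec:compare}

In this section, we show that weak disorder can be transferred from one environment to another.
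We replace the weights one at a time, as in Lindeberg's method, and use a test function for which every replacement has the same sign.
For a positive random variable $w$ with mean $1$, set
\[
    \psi_w(t)\coloneqq\EE\Bigl[\sqrt{1-t+tw}\,\Bigr],\qquad t\in[0,1].
\]

\begin{prop}\label{prop:compare}
    Let $(w_v)$ and $(w'_v)$ be two families of weights of the form \eqref{eq:W}, possibly with different disorder laws and temperatures.
    Assume that $\psi_{w_v}\le\psi_{w'_v}$ on $[0,1]$ for every $v\in V$.
    If weak disorder holds for $(w_v)$, then it holds for $(w'_v)$.
\end{prop}

\begin{proof}
    Take the two families to be independent, and define $Z_n$ and $Z'_n$ by \eqref{eq:Z}.
    Given all the other weights, the right-hand side of \eqref{eq:Z} has the form $c_0+c_1w_v$ with $c_0,c_1\ge0$ and $c_0+c_1>0$.
    The conditional expectation of its square root is $\sqrt{c_0+c_1}\,\psi_{w_v}(c_1/(c_0+c_1))$, which does not decrease when $w_v$ is replaced by $w'_v$.
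    After finitely many replacements, we obtain $\EE[\sqrt{Z_n}]\le\EE[\sqrt{Z'_n}]$.
    Both sequences of square roots are bounded in $L^2$.
    Hence, Lemma~\ref{lem:regular} gives $\EE[\sqrt{W_\infty}]\le\EE[\sqrt{W'_\infty}]$.
\end{proof}

To check the assumption, write $w(b)\coloneqq e^{b\omega-\lambda(b)}$ for $b\ge0$, where $\omega$ has the law of the disorder.

\begin{lem}\label{lem:psi}
    For each $t\in[0,1]$, the map $b\mapsto\psi_{w(b)}(t)$ is non-increasing.
    Moreover,
    \begin{equation}\label{eq:psi}
        \lim_{b\downarrow0}\ \sup_{0<t\le1}\left|\frac{1-\psi_{w(b)}(t)}{t^2b^2}-\frac18\right|=0.
    \end{equation}
\end{lem}

\begin{proof}
    Let $\varphi(x)\coloneqq\sqrt{1-t+tx}$ and $0\le b<b'$.
    As a function of $\omega\in\RN$, the difference $w(b')-w(b)$ changes sign once, from negative to positive.
    Let $x_0>0$ be the common value of $w(b)$ and $w(b')$ at the crossing point.
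    Since $w(b)$ is non-decreasing in $\omega$ and $\varphi$ is concave,
    \[
        \varphi(w(b'))-\varphi(w(b))\le\varphi'(w(b))\bigl(w(b')-w(b)\bigr)\le\varphi'(x_0)\bigl(w(b')-w(b)\bigr).
    \]
    The right-hand side has mean zero, which proves the first claim.

    For the second, we use the identity
    \begin{equation}\label{eq:sqrt}
        1+\frac x2-\sqrt{1+x}=\frac{x^2}{2(1+\sqrt{1+x})^2},\qquad x\ge-1.
    \end{equation}
    Taking $x=t(w(b)-1)$, we obtain
    \[
        \frac{1-\psi_{w(b)}(t)}{t^2b^2}=\frac12\,\EE\left[\Bigl(\frac{w(b)-1}b\Bigr)^2\Bigl(1+\sqrt{1-t+tw(b)}\Bigr)^{-2}\right].
    \]
    As $b\downarrow0$, the variable $(w(b)-1)/b$ converges to $\omega$ in $L^2$, because $\omega$ has exponential moments.
    The last factor is at most $1$.
    Since $1-t+tw(b)$ lies between $w(b)\wedge1$ and $w(b)\vee1$, this factor converges almost surely to $1/4$, uniformly in $t$.
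    Together with $\EE[\omega^2]=1$, this gives \eqref{eq:psi}.
\end{proof}

The first part of the lemma and Proposition~\ref{prop:compare} justify the definition of $\beta_c$.

\begin{cor}\label{cor:mono}
    If weak disorder holds at $\beta$, then it holds at every $\beta'\in[0,\beta]$.
\end{cor}

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:gauss} and~\ref{thm:shift}}\label{sec:proof}

We prove the three theorems in reverse order.

\begin{proof}[Proof of Theorem~\ref{thm:shift}]
    For $y\in\RN^I$, set
    \[
        f_n(y)\coloneqq\int e^{\langle x,y\rangle_n-\langle x,x\rangle_n/2}\,\mu(dx),
        \qquad
        f^*(y)\coloneqq\sup_nf_n(y).
    \]
    Since $f_n(G)$ is a non-negative martingale, $f^*(G)<\infty$ almost surely.
    By absolute continuity, $\PP(f^*(x+G)<\infty)=1$ for $\mu$-almost every $x$.
    Set $z\coloneqq1\vee2R$ and
    \[
        A\coloneqq\bigl\{x\bigm|\PP(f^*(x+G)\le M)\ge\Phi(z)\bigr\}.
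    \]
    Then $\mu(A)\ge1-\varepsilon$ if $M$ is large enough.
    For each $n$, we apply Proposition~\ref{prop:mixture}(i) to the image of $\mu$ under the projection onto $\RN^{I_n}$.
    Since $f_n\le f^*$, the projection maps $A$ into the set considered there.
    This yields \eqref{eq:shift} for $u\ge z^2$ with $C=e^2M$, and a larger $C$ covers $u<z^2$.

    Suppose now that the density $f_\infty$ belongs to $L^p$.
    The martingale $f_n(G)$ is closed by $f_\infty(G)$, so Doob's inequality gives
    \[
        \int\EE\bigl[f^*(x+G)^{p-1}\bigr]\,\mu(dx)=\EE\bigl[f_\infty(G)f^*(G)^{p-1}\bigr]\le\EE\bigl[f^*(G)^p\bigr]<\infty.
    \]
    Hence $A\coloneqq\{x\mid\EE[f^*(x+G)^{p-1}]\le M^{p-1}\}$ satisfies $\mu(A)\ge1-\varepsilon$ for large $M$.
    We conclude as before, using Proposition~\ref{prop:mixture}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
    Lemma~\ref{lem:second} gives $\alpha_c\le\beta_c^2$.
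    Suppose that weak disorder holds at $\beta>0$.
    For a path $\gamma$, define $x(\gamma)\in\RN^V$ by $x_v(\gamma)\coloneqq\beta\sqrt{h(v)}\,\one_{\{v\in\gamma\}}$.
    Then $\PP_\gamma$ is the law of $\omega+x(\gamma)$.
    With $I_n=V_n$, we also have
    \[
        \langle x(\gamma),x(\gamma')\rangle_n\uparrow\beta^2\,\Pi_{\gamma,\gamma'}(h)\qquad\text{as }n\to\infty.
    \]
    Let $A_0$ be as in Lemma~\ref{lem:regular}, and let $\mu$ be the law of $x(S)$ under $P(\,\cdot\mid A_0)$.
    By that lemma, Theorem~\ref{thm:shift} applies to $\mu$ and provides a set $A'\subseteq\RN^V$.
    The set $A\coloneqq\{\gamma\in A_0\mid x(\gamma)\in A'\}$ satisfies $P(A)\ge\EE[W_\infty]-\varepsilon$, and letting $n\to\infty$ in \eqref{eq:shift} gives \eqref{eq:tail}.

    Take $\varepsilon<\EE[W_\infty]$ and $R=1$.
    Integrating \eqref{eq:tail}, we obtain
    \begin{equation}\label{eq:potential}
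        \sup_{\gamma\in A}E\bigl[e^{\beta^2\Pi_{\gamma,S}(h)/2};\,S\in A\bigr]\le1+\frac C2\int_0^\infty e^{-\sqrt u}\,du<\infty.
    \end{equation}
    Thus $\alpha_c\ge\beta^2/2$, which proves \eqref{eq:sandwich}.

    If $\sup_n\EE[W_n^p]<\infty$, then $\QQ$ has the density $W_\infty\in L^p$ with respect to $\PP$.
    The second part of Theorem~\ref{thm:shift} then gives the bound $Ce^{-pu/2}$.
    As in \eqref{eq:potential}, every $a\in(0,p\beta^2/2)$ is admissible in \eqref{eq:alpha}.
    Finally, Examples~\ref{exm:tree} and~\ref{exm:product} show that both constants in \eqref{eq:sandwich} are attained.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    Fix $\eta\in(0,1)$, and choose $\kappa\in(0,1)$ with $\kappa^2\ge1-\eta$ and $2\kappa^{-2}\le2+\eta$.
    Let $w^{\mathrm g}(b)\coloneqq e^{bN-b^2/2}$.
    Applying \eqref{eq:psi} to both disorder laws, we find $\beta_0>0$, depending only on $\kappa$ and the law of $\omega$, such that
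    \[
        \psi_{w^{\mathrm g}(b/\kappa)}\le\psi_{w(b)}\le\psi_{w^{\mathrm g}(\kappa b)}\quad\text{on }[0,1],
        \qquad\forall b\in[0,\beta_0].
    \]
    For $\beta\le\beta_0$, this applies to $b=\beta\sqrt{h(v)}$ for every $v$, because $h\le1$.

    If $\beta^2<(1-\eta)\alpha_c$, then the Gaussian polymer is in weak disorder at $\beta/\kappa$ by Lemma~\ref{lem:second}.
    By Proposition~\ref{prop:compare}, the given polymer is in weak disorder at $\beta$.
    Conversely, if the given polymer is in weak disorder at $\beta$, then so is the Gaussian polymer at $\kappa\beta$.
    Theorem~\ref{thm:gauss} then gives $\beta^2\le2\kappa^{-2}\alpha_c\le(2+\eta)\alpha_c$.

    This proves the second assertion.
    It shows that $\beta_c>0$ when $\alpha_c>0$.
    When $\alpha_c=0$, it shows that strong disorder holds on $(0,\beta_0]$, and so $\beta_c=0$ by Corollary~\ref{cor:mono}.
\end{proof}

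\section{Proof of Corollaries~\ref{cor:kahane} and~\ref{cor:appl}}\label{sec:cor}

We begin with Kahane's conjecture, for which it only remains to choose coordinates.

\begin{proof}[Proof of Corollary~\ref{cor:kahane}]
    We may assume that $\sigma$ has full support.
    By Mercer's theorem, there are continuous functions $x_{j,i}$ such that $k_j(s,t)=\sum_ix_{j,i}(s)x_{j,i}(t)$, uniformly on $T\times T$.
    We realize the fields as $X_j(t)=\sum_ix_{j,i}(t)G_{j,i}$, where $G=(G_{j,i})$ is a standard Gaussian family indexed by $I\coloneqq\NN^2$.
    Let $\tau$ have law $\sigma$ and be independent of $G$.
    By the Cameron--Martin theorem, $M_n$ is the density of the law of $G+x(\tau)$ with respect to that of $G$ on the $\sigma$-field of the coordinates with $j\le n$.
    Uniform integrability of $(M_n)$ therefore implies the assumption of Theorem~\ref{thm:shift}.

    Choose $i_n\uparrow\infty$ so that, with $I_n\coloneqq\{(j,i)\mid j\le n,\ i\le i_n\}$, the kernel $\langle x(s),x(t)\rangle_n$ is uniformly within $1/n$ of $\sum_{j\le n}k_j(s,t)$.
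    Then $\langle x(s),x(t)\rangle_n\to K(s,t)$ for all $s,t\in T$.
    We integrate \eqref{eq:shift} as in \eqref{eq:potential} and apply Fatou's lemma.
    For each $l\in\NN$, this gives a set $A_l\subseteq T$ such that
    \[
        \sigma(A_l)\ge1-\frac1l,
        \qquad
        \sup_{s\in A_l}\int_{A_l}e^{K(s,t)/2}\,\sigma(dt)<\infty.
    \]
    The restrictions $\sigma_l$ of $\sigma$ to $A_l\setminus\bigcup_{l'<l}A_{l'}$ have the required properties.
\end{proof}

For Corollary~\ref{cor:appl}(i), we show that the expected number of collisions stays infinite on every set of paths of positive probability.

\begin{lem}\label{lem:recurrent}
    Under the assumptions of Corollary~\ref{cor:appl}\textup{(i)}, we have $E^{\otimes2}[\Pi(1);\,S^1,S^2\in A]=\infty$ whenever $P(A)>0$.
\end{lem}

\begin{proof}
    Let $o$ be the starting point, and let $p_n$ be the $n$-step transition probability.
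    Normalize $\pi(o)=1$, so that $p_n(x,o)=p_n(o,x)/\pi(x)$.
    For $L\in\NN$, define
    \[
        Y_L\coloneqq\sum_{n=1}^Lp_n(S_n,o),
        \qquad
        R_L\coloneqq E[Y_L]=\sum_{n=1}^Lp_{2n}(o,o).
    \]
    By the spectral theorem, $p_{2n+1}(o,o)\le p_{2n}(o,o)$.
    Hence $\sum_{j=0}^{2L}p_j(o,o)\le2(R_L+1)$, and $R_L\to\infty$ by recurrence.
    For $n\le m\le L$, the Markov property gives $E[p_m(S_m,o)\mid S_1,\ldots,S_n]=p_{2m-n}(S_n,o)$.
    Decomposing at the first visit to $o$, we also have
    \[
        \sum_{m=n}^Lp_{2m-n}(x,o)\le\sum_{j=0}^{2L}p_j(x,o)\le\sum_{j=0}^{2L}p_j(o,o),\qquad\forall x\in\cX.
    \]
    It follows that $E[Y_L^2]\le4R_L(R_L+1)$, so $Y_L/R_L$ is bounded in $L^2(P)$ for large $L$.

    Any weak limit point of $Y_L/R_L$ has mean $1$.
    It is measurable with respect to the tail $\sigma$-field of $S$, since each fixed term of $Y_L$ is negligible after division by $R_L$.
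    For a recurrent chain started from a point, this $\sigma$-field is trivial~\cite{BF}.
    Hence $Y_L/R_L\to1$ weakly in $L^2(P)$, and
    \begin{equation}\label{eq:weak}
        \lim_{L\to\infty}\frac{E[Y_L;\,S\in A]}{R_L}=P(A).
    \end{equation}

    Set $\nu_n(x)\coloneqq P(S_n=x,\,S\in A)$, so that $E^{\otimes2}[\Pi(1);\,S^1,S^2\in A]=\sum_{n,x}\nu_n(x)^2$.
    By the Cauchy--Schwarz inequality,
    \[
        E[Y_L;\,S\in A]^2\le\Biggl(\sum_{n,x}\nu_n(x)^2\Biggr)\sum_{n=1}^L\sum_xp_n(x,o)^2
        \le\Biggl(\sum_{n,x}\nu_n(x)^2\Biggr)\frac{R_L}{\inf_x\pi(x)}.
    \]
    If $\sum_{n,x}\nu_n(x)^2$ were finite, then the limit in \eqref{eq:weak} would be zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:appl}]
    In case (i), Lemma~\ref{lem:recurrent} gives $\alpha_c=0$, so $\beta_c=0$ by Theorem~\ref{thm:main}.
    For the simple random walk on a graph, we take $\pi(x)$ to be the degree of $x$.

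    In case (ii), the collisions after a collision time depend only on the later increments of the two walks.
    Hence $\Pi(1)$ is either almost surely infinite or has a geometric distribution.
    We have $\alpha_c=0$ in the first case and $\alpha_c>0$ in the second, and Theorem~\ref{thm:main} applies.

    In case (iii), we use the following result of Junk and Lacoin~\cite{Junk,JLtail}: for the simple random walk on $\ZN^d$ with $d\ge3$, weak disorder implies that $\sup_n\EE[W_n^p]<\infty$ for every $p\in(1,1+2/d)$.
    By the last assertion of Theorem~\ref{thm:gauss}, $p\beta^2\le2\alpha_c$ for all such $p$ and all $\beta<\beta_c$.
    Letting $p\uparrow1+2/d$ and $\beta\uparrow\beta_c$ gives the upper bound.
    The lower bound is part of \eqref{eq:sandwich}.
\end{proof}

\appendix
\section{Optimality of the constants}\label{sec:examples}

Throughout this appendix, the disorder is Gaussian.

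\begin{exm}\label{exm:tree}
    Let $S$ be the uniform path descending from the root of the binary tree, and let $h\equiv1$.
    Then $P^{\otimes2}(\Pi(1)\ge n)=2^{-n}$.
    For every $A$, the Cauchy--Schwarz inequality over the $2^n$ vertices at depth $n$ gives
    \[
        P^{\otimes2}\bigl(\Pi(1)\ge n,\ S^1,S^2\in A\bigr)\ge2^{-n}P(A)^2.
    \]
    Hence $\alpha_c=\log2$.
    By the theorem of Kahane and Peyri\`ere~\cite{KahanePeyriere}, weak disorder holds if and only if $\beta^2<2\log2$.
    By the same theorem, $(W_n)$ is bounded in $L^p$, $p>1$, if and only if $p\beta^2<2\log2$.
    Thus $\beta_c^2=2\alpha_c$, and the exponents $1/2$ and $p/2$ in Theorem~\ref{thm:gauss} are optimal.
    The same example shows that $1/2$ cannot be increased in Theorem~\ref{thm:shift}.

    Now let the path first wait at the root for a random time that has a polynomial tail and equals zero with positive probability.
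    Then $\Pi(1)$ has no exponential moment.
    On the other hand, $\alpha_c\ge\log2$, as we see by taking $A$ to be the event that the path does not wait.
    The set $A$ in \eqref{eq:alpha} is therefore needed.
\end{exm}

The next example is an independent random translation, of the kind studied in~\cite{ST}.

\begin{exm}\label{exm:product}
    Let $\cX=\{0,1\}$, and let $(S_n)$ be independent with $P(S_n=1)=r_n\coloneqq n^{-3/5}$.
    Set $h(0,n)\coloneqq0$ and $h(1,n)\coloneqq\log n$.
    Then
    \[
        E^{\otimes2}\bigl[e^{a\Pi(h)}\bigr]=\prod_{n=1}^\infty\bigl(1+r_n^2(n^a-1)\bigr),
    \]
    which is finite for $a<1/5$. Hence $\alpha_c\ge1/5$.

    Let $1/5<\beta^2<2/5$, and write $w_j\coloneqq w_{(1,j)}$ and $\xi_j\coloneqq r_j(w_j-1)$.
    Then $W_n=\prod_{j\le n}(1+\xi_j)$ is a product of independent factors with mean $1$.
    For $j\ge2$, a Gaussian computation gives
    \[
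        \EE\bigl[w_j^2;\,w_j\le1/r_j\bigr]=j^{\beta^2}\,\Phi\Bigl(\Bigl(\frac35-\frac{3\beta^2}2\Bigr)\frac{\sqrt{\log j}}\beta\Bigr)\ge\frac12j^{\beta^2}.
    \]
    On $\{w_j\le1/r_j\}$, we have $|\xi_j|\le1$.
    Thus, by \eqref{eq:sqrt},
    \[
        1-\EE\bigl[\sqrt{1+\xi_j}\bigr]\ge\frac1{12}\,\EE\bigl[\xi_j^2;\,w_j\le1/r_j\bigr]\ge\frac{r_j^2}{12}\Bigl(\frac12j^{\beta^2}-2\Bigr).
    \]
    The sum of the right-hand side diverges, so $\EE[\sqrt{W_n}]\to0$ and strong disorder holds.
    Together with Corollary~\ref{cor:mono} and Lemma~\ref{lem:second}, this gives $\beta_c^2=\alpha_c=1/5$.
    For $1/5<\beta^2<2/5$, we have $E^{\otimes2}[e^{\beta^2\Pi(h)/2}]<\infty$ although $W_\infty=0$.
    Finite energy for the kernel $e^{K/2}$ is therefore not sufficient for regularity.
\end{exm}

\section*{Declaration on the use of AI}
This paper, including its proofs, was written by an AI system.

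\end{document}
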